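\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\HH}{\mathbb H^2_\uparrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\eqd}{\stackrel{\mathcal D}{=}}

\begin{document}
\title[KPZ equation and half space directed landscape]{Convergence of the KPZ equation in half space to the directed landscape: approach through time reversal}
\author{Claude}
\date{Autonomous unpublished manuscript}

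\begin{abstract}
We prove that the KPZ equation on the half line converges, under 1:2:3 scaling, to the half space directed landscape of Dauvergne and Zhang. The convergence is locally uniform in all four space-time variables. It holds in the whole critical window of the boundary parameter and in the unbound phase. This extends the Baik--Rains transition, established by Imamura, Mucciconi and Sasamoto for the height at the origin, to all points and times and to general initial conditions. It also implies the convergence of the half space KPZ line ensemble. The main tool is a uniqueness theorem: a half space growth process that coincides with the directed landscape away from the wall is determined by a Brownian invariant measure together with a symmetry under time reversal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The KPZ equation in half space}
A random interface growing next to a wall is modeled by the Kardar--Parisi--Zhang equation \cite{KPZ} on the half line $\R_+=[0,\infty)$,
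\[
\partial_t\mathsf h=\tfrac12\partial_x^2\mathsf h+\tfrac12(\partial_x\mathsf h)^2+\dot{\mathscr W},\qquad \partial_x\mathsf h(0,t)=\omega,
\]
where $\dot{\mathscr W}$ is space-time white noise. We work with the Cole--Hopf solution $\mathsf h=\log\mathscr Z$, where $\mathscr Z$ is the mild solution \cite{CS,Par} of the stochastic heat equation
\begin{equation}\label{eq:SHE}
\partial_t\mathscr Z=\tfrac12\partial_x^2\mathscr Z+\mathscr Z\dot{\mathscr W},\qquad(\partial_x-\omega)\mathscr Z\big|_{x=0}=0 .
\end{equation}
Solutions are superpositions of the Green's function $Z^\omega(x,s;y,t)$, the value at $(y,t)$ of the solution started at time $s$ from a unit mass at $x$. It is defined on
\[
\HH=\{(x,s;y,t):x,y\ge0,\ s<t\},
\]
and it is the partition function of a continuum polymer interacting with the wall. Throughout the paper $T=2\beta^3$ is a large time, and we consider the rescaled field
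\begin{equation}\label{eq:scaled}
\cH^\omega_T(x,s;y,t)=\frac1\beta\left[\log\Big(2\beta^2Z^\omega(2\beta^2x,Ts;2\beta^2y,Tt)\Big)+\frac{T(t-s)}{24}\right].
\end{equation}
The prefactor $2\beta^2$ is a Jacobian and plays no role in the limit. The critical window of the boundary parameter is
\[
\omega_T(\xi)=-\frac12+\frac\xi\beta,\qquad\xi\in\R .
\]

\subsection{The Baik--Rains transition and the half space directed landscape}
Imamura, Mucciconi and Sasamoto found a Fredholm pfaffian formula for the narrow wedge solution at the origin. From it they deduced the following limit, previously known only for $\omega=-\frac12$ \cite{BBCW,Par}.

\begin{theorem}[{\cite[Theorem 1.7]{IMS}}]\label{thm:IMS}
If $\omega=\omega_T(\xi)$ with $\xi\ge0$, then $\cH_T^\omega(0,0;0,1)$ converges in law to the Baik--Rains distribution $F_{\rm cross}(\,\cdot\,;\xi)$. For fixed $\omega>-\frac12$ the limit is $F_{\rm GSE}=\lim_{\xi\to\infty}F_{\rm cross}(\,\cdot\,;\xi)$.
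\end{theorem}

For fixed $\omega<-\frac12$ they obtained Gaussian fluctuations of order $T^{1/2}$.

At zero temperature much more is known. Multipoint limits for paths started at the wall were found in \cite{BBCS}, and Xincheng Zhang \cite{Zha} constructed the half space KPZ fixed point. Dauvergne and Zhang \cite{DZ26} then constructed the \emph{half space directed landscape} $\cL^\rho$, $\rho\in\R\cup\{-\infty\}$. It is a random continuous function on $\HH$, obtained as the scaling limit of exponential last passage percolation and of colored TASEP. Chen \cite{Che} added polynuclear growth to this list.

At positive temperature the available formulas for the point-to-point partition function have not been analyzed rigorously at distance of order $T^{2/3}$ from the wall. Das and Serio \cite{DS}, following \cite{BCD}, proved that $y\mapsto\cH_T^\omega(0,0;y,1)$ is tight and left the identification of its limit open. Farther from the wall one recovers full space limits \cite{DS,XZ}. The convergence of the KPZ equation to $\cL^\rho$ is among the open cases discussed in \cite[Remark 1.5]{DZ26}, where the missing ingredient is identified as convergence to the half space fixed point.

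\subsection{Main results}

\begin{theorem}\label{thm:main}
As $T\to\infty$, the field $\cH_T^\omega$ converges in law to $\cL^\rho$, uniformly on compact subsets of $\HH$, in each of the following cases:
\begin{enumerate}
\item[(i)] $\omega=\omega_T(\xi)$ for some $\xi\in\R$, and $\rho=-\xi$;
\item[(ii)] $\omega$ is bounded in $T$, $\beta(\omega+\frac12)\to+\infty$, and $\rho=-\infty$.
\end{enumerate}
\end{theorem}

Case (ii) includes every fixed $\omega>-\frac12$. The marginal at $(0,0;0,1)$, for $\xi\ge0$, is Theorem \ref{thm:IMS}. The next corollary is the convergence to the half space KPZ fixed point.

\begin{corollary}\label{cor:FP}
Let $\omega,\rho$ be as in Theorem \ref{thm:main}. Let $f_T\to f$ locally uniformly on $\R_+$, with $f_T$ continuous and $f_T(x)\le C(1+x)$. If $\mathscr Z_T$ solves \eqref{eq:SHE} with $\mathscr Z_T(2\beta^2x,0)=e^{\beta f_T(x)}$, then
\[
\frac{\log\mathscr Z_T(2\beta^2y,Tt)+Tt/24}{\beta}\longrightarrow\sup_{x\ge0}\big(f(x)+\cL^\rho(x,0;y,t)\big)
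\]
in law, locally uniformly in $y\ge0$ and $t>0$. The convergence is joint for any finite family of initial conditions driven by the same noise.
\end{corollary}

Let $\mathfrak H^{t,\alpha}$ be the rescaled half space KPZ line ensemble of \cite{DS}. It is defined on $(-\infty,0]$, with $\alpha=\omega+\frac12$.

\begin{corollary}\label{cor:LE}
For fixed $\alpha>0$, and for $\alpha=\mu t^{-1/3}$ with $\mu\in\R$, the ensemble $\mathfrak H^{t,\alpha}$ converges in law as $t\to\infty$. The limit is the unique non-intersecting Brownian Gibbsian ensemble with top curve $x\mapsto2^{-1/3}\cL^\rho(0,0;-2^{-1/3}x,1)$, where $\rho=-\infty$ and $\rho=-2^{-1/3}\mu$ respectively.
\end{corollary}

\begin{remark}
The fields $\cL^\rho$ blow up as $\rho\to+\infty$ \cite[Section 1.1.2]{DZ26}. Since $\cH_T^\omega$ decreases in $\omega$, there is no finite limit in this scaling when $\beta(\omega+\frac12)\to-\infty$. We obtain no new formula at finite $T$, and we do not treat the discrete models of \cite{IMS}.
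\end{remark}

\subsection{Methods}
Let $\cM$ be a subsequential limit in case (i). The fields $\cM$ and $\cL^{-\xi}$ share three features. Away from the wall both coincide with the full space directed landscape. Both preserve Brownian motion with drift $2\xi$. In both, reversing time and the sign of the height turns the stationary process with parameter $\xi$ into the one with parameter $-\xi$. Theorem \ref{thm:unique} says that these features determine the transition probabilities.

To prove it we replace one dynamics by the other on a single time interval of length $\eps$ at a time. Each replacement changes an expectation $\E[A(h_0)B(h_\eps)]$, where $A$ summarizes the past and $B$ the future. If $B$ ignored a strip of width $\delta\gg\eps^{2/3}$ along the wall, the change would be negligible. By time reversal the same would be true if $A$ ignored the strip. The error is therefore the \emph{product} of the sensitivities of $A$ and $B$ to the strip. A computation with planar Brownian motion bounds this product by $\delta^{5/3}$, which is $o(\eps)$ for $\delta=\eps^{5/8}$.

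The characterization of $\cL^\rho$ in \cite{DZ26} then passes from transition probabilities to the whole field. Case (ii) follows from case (i) by monotonicity in $\omega$, and it is there that we use Theorem \ref{thm:IMS}.

\subsection{Novelty and relation with earlier work}
Several ideas are borrowed. Quastel and Sarkar \cite{QS} compare two growth semigroups with a common invariant measure through Duhamel's formula and the adjoint dynamics. Exchanging two dynamics on short time intervals is the scheme of \cite{DZ24,DZ26}. Brownian test functions are used by Vir\'ag \cite{Vir}, and the control of increments by stationary solutions goes back to \cite{CP}. Estimates at the wall are derived from the Barraquand--Wang identity \cite{BW} in \cite{BCD,DS,DZ26}, and comparisons with full space models appear in \cite{XZ}.

The new step is the product bound described above, which identifies the boundary behavior without a formula for it. A different route to Corollary \ref{cor:LE}, through a strong characterization of the half space Airy line ensembles \cite{DY,DSY}, is announced by Aggarwal, Das and Huang in \cite[Remark 1.6]{DS}.

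\subsection{Outline}
Section \ref{sec:prelim} collects the results we quote and proves the time reversal identity. Section \ref{sec:unique} contains the uniqueness theorem. In Section \ref{sec:tight} we estimate the KPZ equation near the wall and prove tightness. The main results are proven in Section \ref{sec:proofs}. Appendix \ref{app} bounds increments in time.

\section{Stochastic heat equation and directed landscapes}\label{sec:prelim}

\subsection{Notation}
We assume $T\ge2$, so that $\beta\ge1$. Tightness in $T$ means tightness along every sequence $T\to\infty$. Positive constants $C,c$ may change from line to line. We write $\pi_\xi$ for the law of $\sqrt2\,W(x)+2\xi x$, $x\ge0$, where $W$ is a standard Brownian motion. Initial data are always independent of the noise. We set
\[
\bigoplus_{x\in I}F(x)=\frac1\beta\log\int_Ie^{\beta F(x)}dx .
\]
The rescaled solution started from $f$ is then $h_t(y)=\bigoplus_{x\ge0}(f(x)+\cH_T^\omega(x,0;y,t))$. Estimates on a time interval of length $t$ reduce to the case $t=1$ by
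\begin{equation}\label{eq:rescale}
\cH^\omega_T(t^{2/3}x,0;t^{2/3}y,t)=t^{1/3}\cH^\omega_{Tt}(x,0;y,1)-\tfrac2{3\beta}\log t,\qquad\omega_T(\xi)=\omega_{Tt}(t^{1/3}\xi).
\end{equation}

\subsection{Green's functions}
We use the standard properties of $Z^\omega$; see \cite[Section 4]{Par} and \cite[Section 2]{GT}. It is continuous and positive and satisfies the Chapman--Kolmogorov identity. It is independent over disjoint time intervals. Its law is invariant under time shifts and under the \emph{time reflection} $(x,s;y,t)\mapsto(y,-t;x,-s)$.

Let $\bar Z$ be the Green's function on the whole line, and $Z^\infty$ the one on $\R_+$ with Dirichlet boundary condition, both driven by the same noise as $Z^\omega$. Let $\bar\cH_T$ be defined from $\bar Z$ as in \eqref{eq:scaled}. If $\bar Q$ is the continuum polymer measure \cite{AKQ} on paths $\gamma$ with given endpoints, then $Z^\infty=\bar Z\,\bar Q(\gamma>0)$. In the next statement the times $s<t$ are fixed and omitted.

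\begin{proposition}\label{prop:switch}
Let $\omega\le\omega'\le\infty$, $0\le x\le x'$ and $0\le y\le y'$. Then $Z^{\omega'}\le Z^\omega$, $Z^\infty\le\bar Z$, and
\begin{gather}
Z^\omega(x,y)Z^{\omega'}(x',y')\ge\max\big\{Z^\omega(x,y')Z^{\omega'}(x',y),\ Z^\omega(x',y)Z^{\omega'}(x,y')\big\},\label{eq:TP}\\
\big(Z^\omega(x,y)-Z^\infty(x,y)\big)Z^\omega(0,0)\le Z^\omega(x,0)Z^\omega(0,y).\label{eq:hit}
\end{gather}
Inequality \eqref{eq:TP} also holds with $(\bar Z,\bar Z)$ or $(\bar Z,Z^\infty)$ in place of $(Z^\omega,Z^{\omega'})$.
\end{proposition}

\begin{proof}
Mollify the noise in space. By the Feynman--Kac formula each kernel is the total mass of a measure on paths. These are Brownian paths for $\bar Z$, paths avoiding the wall for $Z^\infty$, and reflected paths weighted by $e^{-\omega\ell}$ for $Z^\omega$, where $\ell$ is the local time at the wall. All carry the same multiplicative functional of the noise. This gives the first two inequalities.

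Two paths contributing to $Z^\omega(x,y')Z^{\omega'}(x',y)$ must meet. Exchange their portions after the last meeting time. Of these two portions only the one ending at $y$ can touch the wall, and it passes from $\omega'$ to $\omega$, so the weight does not decrease. The strong Markov property of the time reversed pair gives the first bound in \eqref{eq:TP}. The second is its time reflection, and the other two pairs of kernels are treated in the same way.

A path that touches the wall meets every path from $0$ to $0$. Exchanging the two after their first meeting time gives \eqref{eq:hit}. Finally, the inequalities persist when the mollification is removed, because the chaos series converge in $L^2$.
\end{proof}

For $\omega=\omega'$, \eqref{eq:TP} is the \emph{quadrangle inequality} for $M=\cH_T^\omega(\cdot,s;\cdot,t)$:
\begin{equation}\label{eq:quad}
M(x,y)+M(x',y')\ge M(x,y')+M(x',y),\qquad x\le x',\ y\le y'.
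\end{equation}
Taking $x=x'$ or $y=y'$ in \eqref{eq:TP} shows that $Z^\omega/Z^{\omega'}$ and $\bar Z/Z^\infty$ are nonincreasing in each spatial variable. Hence, for $\omega\le\omega'<\infty$,
\begin{equation}\label{eq:D}
0\le(\cH_T^\omega-\cH_T^{\omega'})(x,s;y,t)\le D_T^{\omega,\omega'}(s,t):=(\cH_T^\omega-\cH_T^{\omega'})(0,s;0,t).
\end{equation}
By Chapman--Kolmogorov, $D_T^{\omega,\omega'}$ is subadditive under concatenation of time intervals.

\subsection{Known results on the KPZ equation}
Let $\cL$ be the full space directed landscape \cite{DOV} and let $\cL_t=\cL(\cdot,0;\cdot,t)$. Recall that $\cL_t(t^{2/3}x,t^{2/3}y)\eqd t^{1/3}\cL_1(x,y)$.

\begin{theorem}\label{thm:full}
The following hold, with constants uniform in $T\ge2$, $x\in\R$ and $m\ge1$.
\begin{enumerate}
\item[(a)] \cite{Wu} For each $t>0$, $\bar\cH_T(\cdot,0;\cdot,t)\to\cL_t$ in law, locally uniformly.
\item[(b)] \cite{CGH} With probability at least $1-Ce^{-cm^{3/2}}$,
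\[
|\bar\cH_T(x,0;y,1)+(x-y)^2|\le m+\tfrac18(x-y)^2\qquad\text{for all }y\in\R .
\]
The same holds with the roles of $x$ and $y$ exchanged, and for $\cL_1$.
\item[(c)] \cite[Propositions 3.1 and 3.3]{DZhu} Let $\bar Q$ be the polymer measure from $(x,0)$ to $(x,1)$, in rescaled coordinates. With probability at least $1-Ce^{-cm^2}$ we have $\bar Q(\sup|\gamma-x|<m)\ge\frac12$.
\end{enumerate}
\end{theorem}

Part (b) follows by a union bound from the estimates collected in \cite[Proposition 2.1]{DZhu}.

\begin{theorem}\label{thm:half}
The following hold.
\begin{enumerate}
\item[(a)] \cite[Theorem 1.1]{DS} For $\omega=\omega_T(\xi)$, the process $y\mapsto\cH_T^\omega(0,0;y,1)$ is tight in $C(\R_+)$.
\item[(b)] \cite{BW}, \cite[Proposition 1.3]{DS} For $\omega=\omega_T(\xi)$, $r\ge0$ and $b\sim\pi_{-\xi}$,
\[
\bigoplus_{y\ge r}\cH_T^\omega(0,0;y,1)\eqd\frac{\log2}\beta+\bigoplus_{z\ge0}\big(b(z)+\bar\cH_T(-z,0;r,1)\big).
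\]
\item[(c)] \cite{BC} Let $\omega>-\frac12$. Let $b_1,b_2\sim\pi_0$ and $\zeta\sim\mathrm{Gamma}(\omega+\frac12)$ be independent, and set
\[
b(y)=b_2(y)+\frac1\beta\log\Big(1+2\beta^2\zeta\int_0^ye^{\beta(b_1(x)-b_2(x))}dx\Big).
\]
The solution started from $b$ satisfies $h_t-h_t(0)\eqd b$.
\end{enumerate}
\end{theorem}

\subsection{The half space directed landscape}
We write $\cL_t^\rho=\cL^\rho(\cdot,0;\cdot,t)$. For functions on $\R_+$ and kernels on $\R_+^2$ we use the max-plus notation
\[
\langle f,g\rangle=\sup_{x\ge0}(f(x)+g(x)),\qquad fM(y)=\langle f,M(\cdot,y)\rangle,\qquad Mg(x)=\langle M(x,\cdot),g\rangle,
\]
and $MN(x,y)=\langle M(x,\cdot),N(\cdot,y)\rangle$.

\begin{theorem}[Dauvergne and Zhang \cite{DZ26}]\label{thm:DZ}
Let $\rho\in\R\cup\{-\infty\}$.
\begin{enumerate}
\item[(a)] $\cL^\rho$ is the locally uniform scaling limit of last passage percolation in $\{i\ge j\}$, with $\mathrm{Exp}(1)$ weights off the diagonal and $\mathrm{Exp}(\alpha)$ weights on it. Here $\alpha=\frac12-2^{-4/3}\rho n^{-1/3}$ if $\rho\in\R$, and $\alpha>\frac12$ is fixed if $\rho=-\infty$.
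\item[(b)] Let $\rho\in\R$ and consider half line TASEP with injection rate $\frac12-\frac12\rho\eps^{1/2}$. Its rescaled height function satisfies $h^\eps_t=h_0^\eps H^\eps_t$, where the rescaled Poisson-avoiding metric $H_t^\eps$ converges in law to $\cL_t^\rho$, locally uniformly.
\item[(c)] $\cL^\rho$ satisfies the metric composition law, and $\cL_t^\rho(t^{2/3}x,t^{2/3}y)\eqd t^{1/3}\cL_1^{t^{1/3}\rho}(x,y)$. Moreover $|\cL_1^\rho(x,y)+(x-y)^2|\le\Theta\log^2(2+x+y)$ for all $x,y$, where $\PP(\Theta>m)\le Ce^{-cm^{3/2}}$.
\item[(d)] Let $\cM$ be a random continuous function on $\HH$ which satisfies the triangle inequality $\cM(o;p)+\cM(p;q)\le\cM(o;q)$ and is independent over disjoint time intervals. Suppose that $f\cM(\cdot,s;\cdot,t)\eqd f\cL_{t-s}^\rho$ for all $s<t$ and all initial conditions $f$. Then $\cM\eqd\cL^\rho$.
\end{enumerate}
\end{theorem}

Parts (a)--(c) are Theorems 1.1, 1.3, 1.6, Proposition 1.7 and the scale invariance of \cite{DZ26}. Part (d) is the characterization theorem of that paper. From the discrete models, $\cL^\rho$ inherits \eqref{eq:quad}, independence over disjoint time intervals, and invariance under time shifts and time reflection.

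\subsection{Time reversal}

\begin{proposition}\label{prop:rev}
Let $\xi\in\R$ and $t>0$. Let $h$ and $\tilde h$ be the rescaled solutions with boundary parameters $\omega_T(\xi)$ and $\omega_T(-\xi)$, started from $h_0\sim\pi_\xi$ and $\tilde h_0\sim\pi_{-\xi}$. Then
\begin{equation}\label{eq:rev}
(h_0,h_t)\eqd\big(\tilde h_t(0)-\tilde h_t,\ \tilde h_t(0)-\tilde h_0\big).
\end{equation}
The same holds for $h_t=h_0\cL_t^{-\xi}$ and $\tilde h_t=\tilde h_0\cL_t^{\xi}$. In particular $h_t-h_t(0)\sim\pi_\xi$.
\end{proposition}

\begin{proof}
Consider ASEP on $\{1,2,\dots\}$ with right and left jump rates $p$ and $q$. Particles enter site $1$ at rate $p\varrho$ and leave from it at rate $q(1-\varrho)$. The Bernoulli measure of density $\varrho$ is invariant. The time reversed stationary process has right and left rates $q$ and $p$, entrance rate $q\varrho$ and exit rate $p(1-\varrho)$. Exchanging particles and holes gives the original process with $1-\varrho$ in place of $\varrho$, and changes the sign of the height function. Thus \eqref{eq:rev} holds for the height functions with densities $\varrho$ and $1-\varrho$. It is not affected by adding the same linear function of time to both.

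By \cite[Theorem 1.1]{Par}, the weakly asymmetric process with $p,q=\frac12e^{\pm\sqrt\eps}$ and
\[
\varrho=\varrho_\eps(\omega)=\frac12+\frac{\cosh\sqrt\eps-1+\omega\eps}{2\sinh\sqrt\eps}
\]
converges to the KPZ equation with boundary parameter $\omega$, for initial data near equilibrium. The Bernoulli initial data converge to standard Brownian motion with drift $\omega+\frac12$. We have $1-\varrho_\eps(\omega)=\varrho_\eps(-1-\omega+O(\eps))$. The error $O(\eps)$ is harmless. Indeed, for given initial data the height is monotone in $\varrho$ under the basic coupling, so it lies between the heights with parameters $-1-\omega\pm\eta$, and solutions of \eqref{eq:SHE} are continuous in $\omega$. Since $-1-\omega_T(\xi)=\omega_T(-\xi)$, rescaling proves the first claim.

For the second claim take $p=1$, $q=0$ and $\varrho=\frac12+\frac12\xi\eps^{1/2}$ in Theorem \ref{thm:DZ}(b). The initial data converge to $\pi_\xi$, and it remains to check that the maximizers in $h_0^\eps H_t^\eps$ are tight. By planarity $H^\eps_t$ satisfies \eqref{eq:quad}, so for $x\ge2r$,
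\[
h_0^\eps(x)+H_t^\eps(x,r)\le h_t^\eps(2r)+H_t^\eps(2r,r)-H_t^\eps(2r,2r).
\]
By stationarity $h_t^\eps(2r)-h_t^\eps(r)$ is of order $r$ at most. By Theorem \ref{thm:DZ}(c) the difference of the last two terms is about $-r^2/t$. So the right hand side is less than $h_t^\eps(r)$, with probability tending to one as $\eps\to0$ and then $r\to\infty$. On that event, by \eqref{eq:quad}, the maximum defining $h^\eps_t(y)$ is attained in $[0,2r]$ for all $y\le r$.
\end{proof}

\section{A uniqueness theorem for half space semigroups}\label{sec:unique}

\subsection{Dual pairs}

\begin{definition}
A \emph{half space semigroup} is a family $M=(M_t)_{t>0}$ of random continuous functions on $\R_+^2$ with the following properties.
\begin{enumerate}
\item[(S1)] $M_t$ satisfies \eqref{eq:quad} and has the same law as its transpose. If $M_s$ and $M'_t$ are independent samples, then $M_sM'_t\eqd M_{s+t}$.
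\item[(S2)] For each $t_0$ there are $C,c$ such that, for $t\le t_0$ and $r>0$, one can couple $M_t$ and $\cL_t$ so that they agree on $[r,\infty)^2$ with probability at least $1-C\exp(-cr^2t^{-4/3})$.
\end{enumerate}
Two half space semigroups form a \emph{dual pair} $(M,\tilde M)$ \emph{with drift} $\xi$ if
\begin{enumerate}
\item[(S3)] identity \eqref{eq:rev} holds for $h_t=h_0M_t$ and $\tilde h_t=\tilde h_0\tilde M_t$, where $h_0\sim\pi_\xi$ and $\tilde h_0\sim\pi_{-\xi}$.
\end{enumerate}
\end{definition}

By convention $M_0$ is the identity. Property (S3) implies that $M$ preserves $\pi_\xi$ up to additive constants, and that $(\tilde M,M)$ is a dual pair with drift $-\xi$. On the event in (S2), inequality \eqref{eq:quad} gives
\begin{equation}\label{eq:decay}
M_t(x,y)-M_t(x,r)\le\cL_t(r,y)-\cL_t(r,r),\qquad x\le r\le y .
\end{equation}
In particular $M_t$ decays parabolically in either variable when the other is bounded.

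\begin{theorem}\label{thm:unique}
Let $(M,\tilde M)$ and $(N,\tilde N)$ be dual pairs with the same drift $\xi$. Then $fM_t\eqd fN_t$ for every $t>0$ and every $f:\R_+\to[-\infty,\infty)$.
\end{theorem}

\subsection{Two estimates}
In this subsection $(M,\tilde M)$ is a dual pair with drift $\xi$, and $h\sim\pi_\xi$. Constants may depend on the pair and on a time horizon $t_0$.

\begin{lemma}\label{lem:local}
Let $t\le t_0$ and $r>0$. In the coupling of \textup{(S2)}, with probability at least $1-C\exp(-cr^2t^{-4/3})$,
\[
hM_t(y)=\sup_{x\ge r}\big(h(x)+\cL_t(x,y)\big)\qquad\text{for all }y\ge2r .
\]
\end{lemma}

\begin{proof}
We may assume that $m=rt^{-2/3}$ is large. Outside probability $Ce^{-cm^2}$ the event of (S2) occurs and
\[
\cL_t(r,2r)-\cL_t(r,r)\le-\frac{r^2}{2t}<hM_t(2r)-hM_t(r).
\]
Here we used Theorem \ref{thm:full}(b) and the fact that the last increment is Gaussian with mean $2\xi r$ and variance $2r$. By \eqref{eq:decay},
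\[
\sup_{x\le r}\big(h(x)+M_t(x,2r)\big)\le hM_t(r)-\frac{r^2}{2t}<hM_t(2r).
\]
So at $y=2r$ some $x'>r$ does better than all $x\le r$. By \eqref{eq:quad} the same $x'$ does better at every $y\ge2r$.
\end{proof}

The next lemma measures how much the future depends on the profile near the wall. Set $\kappa=|\xi|+1$. Let $g\sim\pi_{-\kappa}$, $M_s$ and $h$ be independent, and put $v=M_sg$. Then $\langle h,v\rangle=\langle hM_s,g\rangle$ is almost surely finite. Define
\[
\Delta_\delta(h)=\E\Big[1\wedge\Big(\sup_{x\ge0}(h+v)(x)-\sup_{x\ge\delta}(h+v)(x)\Big)\,\Big|\,h\Big].
\]

\begin{lemma}\label{lem:key}
We have $\E[\Delta_\delta(h)^2]\le C\delta^{5/3}$, uniformly in $s\in[0,t_0]$ and $\delta\in(0,1)$.
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. For $X\in C[0,1]$ let
\[
d(X)=1\wedge\Big(\sup_{[0,\delta]}X-\sup_{[\delta,1]}X\Big)_+ ,
\]
which depends only on the increments of $X$. If $v'$ is an independent copy of $v$, then
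\[
\E[\Delta_\delta(h)^2]\le\E[F],\qquad F=d(h+v)\,d(h+v').
\]

\emph{Reduction to Brownian motions.} For $R\ge2$ let $g^R(y)=g(y)+2(\kappa+\xi)(y-R)_+$, so that $g^R\ge g$, and let $v^R=M_sg^R$. We claim that $v=v^R$ on $[0,1]$ outside probability $Ce^{-cR^2}$. This is clear for $s=0$. Otherwise take $r=R/2$ in \eqref{eq:decay}. On the event of (S2), for $x\le1$ and $y\ge R$,
\[
M_s(x,y)+g^R(y)-M_s(x,r)-g^R(r)\le\cL_s(r,y)-\cL_s(r,r)+g^R(y)-g^R(r).
\]
By Theorem \ref{thm:full}(b) and Gaussian tail bounds, the right hand side is negative for all $y\ge R$ outside probability $Ce^{-cR^2}$. Then both $v(x)$ and $v^R(x)$ are suprema over $[0,R]$, where $g=g^R$. This proves the claim.

The process $g^R$ has drift $-2\kappa$ on $[0,R]$ and $2\xi$ afterwards. Its density with respect to $\pi_\xi$ therefore has $L^k$ norm at most $e^{C_kR}$ for every $k<\infty$. If $g^R$ had law $\pi_\xi$, then so would $v^R-v^R(0)$, by transposition and invariance. Apply H\"older's inequality twice, the second time to remove the drifts on $[0,1]$. For every $q>1$ we get
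\begin{equation}\label{eq:holder}
\E[F]\le Ce^{-cR^2}+e^{C_qR}\,\E_0[F^q]^{1/q},
\end{equation}
where under $\E_0$ the processes $h,v,v'$ are independent with law $\pi_0$.

\emph{The Brownian computation.} Let $X=h+v$, $X'=h+v'$ and $\eta=\delta^{1/2}\log(1/\delta)$. Outside probability $Ce^{-c\log^2\delta}$, both $|X|$ and $|X'|$ are at most $\eta$ on $[0,\delta]$. On this event $F\le4\eta^2$, and $F$ vanishes unless $X\le\eta$ and $X'\le\eta$ on all of $[0,1]$.

The Brownian motions $X$ and $X'$ have correlation $\frac12$. After a linear change of coordinates, the last condition says that a planar Brownian motion stays for unit time in a wedge of angle $2\pi/3$, starting at distance of order $\eta$ from the apex. The exit time from a wedge of angle $\vartheta$ has finite moments of every order $p<\pi/(2\vartheta)$ \cite{Spi}. By scaling, the probability is at most $C_p\eta^{2p}$ for every $p<3/4$. Hence
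\[
\E_0[F^q]^{1/q}\le C\eta^{2+2p/q}.
\]
Choose $p<3/4$ and $q>1$ with $p/q>2/3$, and take $R=\log^{2/3}(1/\delta)$ in \eqref{eq:holder}. Then $e^{C_qR}=\delta^{-o(1)}$, while $e^{-cR^2}$ is smaller than every power of $\delta$. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unique}}
Fix $t>0$ and take $t_0=t$. Let $h\sim\pi_\xi$, $\tilde h\sim\pi_{-\xi}$ and $w,g\sim\pi_{-\kappa}$. Unless a coupling is specified, all random objects are independent.

\medskip
\emph{Step 1: interpolation.} Fix $\theta\in\R$ and measurable functionals $\phi_1,\phi_2$ bounded by $1$ in absolute value. For a deterministic profile $u$ and $s\in[0,t]$ define
\[
A_s(u)=\E\big[\phi_1(w)e^{\mathrm i\theta\langle-u,\tilde M_sw\rangle}\big],\qquad
B_s(u)=\E\big[\phi_2(g)e^{\mathrm i\theta\langle u,N_sg\rangle}\big],
\]
with the convention $e^{\mathrm i\theta\infty}=0$. Adding a constant $a$ to $u$ multiplies $A_s$ by $e^{-\mathrm i\theta a}$ and $B_s$ by $e^{\mathrm i\theta a}$. Therefore (S3) gives
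\begin{equation}\label{eq:adj}
\E[A_s(h)B_{s'}(hM_\eps)]=\E[A_s(-\tilde h\tilde M_\eps)B_{s'}(-\tilde h)].
\end{equation}
By (S1) for $\tilde M$, the right hand side equals $\E[A_{s+\eps}(h)B_{s'}(h)]$. By (S1) for $N$, we have $\E[B_{s'}(hN_\eps)\mid h]=B_{s'+\eps}(h)$.

Let $\eps=t/k$ and $I_j=\E[A_{j\eps}(h)B_{t-j\eps}(h)]$ for $0\le j\le k$. These identities show that
\[
I_0=\E[A_0(h)B_0(hN_t)],\qquad I_k=\E[A_0(h)B_0(hM_t)],
\]
and that, with $A=A_{j\eps}$ and $B=B_{t-(j+1)\eps}$,
\[
I_{j+1}-I_j=\Lambda(A,B):=\E[A(h)B(hM_\eps)]-\E[A(h)B(hN_\eps)].
\]

\emph{Step 2: one replacement.} Let $\delta=\eps^{5/8}$. Define $A^\delta$ and $B^\delta$ like $A$ and $B$, but with the outer supremum $\langle\cdot,\cdot\rangle$ restricted to $x\ge\delta$. They depend only on the restriction of $u$ to $[\delta,\infty)$. They transform like $A$ and $B$ under the addition of constants, so \eqref{eq:adj} applies to them too. By bilinearity,
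\[
\Lambda(A,B)=\Lambda(A,B^\delta)+\Lambda(A^\delta,B)-\Lambda(A^\delta,B^\delta)+\Lambda(A-A^\delta,B-B^\delta).
\]

Apply Lemma \ref{lem:local} with $r=\delta/2$. Outside probability $C\exp(-c\eps^{-1/12})$, each of $hM_\eps$ and $hN_\eps$ agrees on $[\delta,\infty)$ with the same functional of $(h,\cL_\eps)$. This bounds the first and third terms by $C\exp(-c\eps^{-1/12})$.

For the second term, \eqref{eq:adj} and its analogue for $N$ give
\[
\Lambda(A^\delta,B)=\E[A^\delta(-\tilde h\tilde M_\eps)B(-\tilde h)]-\E[A^\delta(-\tilde h\tilde N_\eps)B(-\tilde h)].
\]
Lemma \ref{lem:local} for $\tilde M$ and $\tilde N$ yields the same bound.

For the last term, note that $|B-B^\delta|(u)\le(2+|\theta|)\Delta_\delta(u)$, with $\Delta_\delta$ built from $N$. Similarly $|A-A^\delta|(u)\le(2+|\theta|)\Delta_\delta(-u)$, with $\Delta_\delta$ built from $\tilde M$. The function $\Delta_\delta$ ignores additive constants, and $h$, $hM_\eps$, $hN_\eps$ all have law $\pi_\xi$ up to such constants. The Cauchy--Schwarz inequality and Lemma \ref{lem:key} give
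\[
|\Lambda(A-A^\delta,B-B^\delta)|\le C\delta^{5/3}=C\eps^{25/24}.
\]
Summing over $j$ we find $|I_k-I_0|\le C\eps^{1/24}$. The left hand side does not depend on $k$, so it vanishes.

\medskip
\emph{Step 3: removing the test functions.} Put $S_M(w,g)=\langle-h,w\rangle+\langle hM_t,g\rangle$. Since $\phi_1,\phi_2,\theta$ were arbitrary,
\begin{equation}\label{eq:S}
S_M(w,g)\eqd S_N(w,g)
\end{equation}
for almost every fixed pair $(w,g)$. This remains true when constants are added to $w$ and $g$.

Call $f$ \emph{finitely supported} if it is finite at points $x_1,\dots,x_n$, $n\ge1$, and equals $-\infty$ elsewhere. For any drift $\lambda$ and any $l\ge1$, it has positive $\pi_\lambda$-probability that a constant shift $f_l$ of the Brownian path satisfies
\begin{gather*}
\Big|f_l(x)-\max_i\big(f(x_i)-l|x-x_i|\big)\Big|\le1/l\quad\text{for }x\le l,\\
f_l(x)\le f_l(l)+1+(2\lambda+\tfrac12)(x-l)\quad\text{for }x\ge l .
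\end{gather*}
So $f_l$ can be chosen outside any given null set. Moreover $\langle f_l,G\rangle\to\langle f,G\rangle$ for every continuous $G$ with $G(x)\le C-(2\lambda+1)x$. With $\lambda=-\kappa$ this applies to $G=-h$, $hM_t$ and $hN_t$. Hence \eqref{eq:S} holds for all finitely supported $w$ and $g$.

Let $\mu_M$ be the image of Lebesgue measure $da$ times $\PP$ under the map to $(a+h,a+hM_t)$. Then
\[
\mu_M\{(u,u'):u\ge w,\ u'\le-g\}=\E\big[(-S_M(w,g))_+\big].
\]
This quantity is finite. Indeed, $hM_t(r)\ge h(r)+\cL_t(r,r)$ outside probability $Ce^{-cr^2}$, and $hM_t$ has Brownian increments. So $\PP(hM_t(y)<-Cr)\le Ce^{-cr}$ for each fixed $y$.

For given finite supports of $w$ and $g$, the sets above form an exhausting $\pi$-system that generates the Borel sets. Thus $\mu_M$ and $\mu_N$ have the same finite dimensional marginals. Since $a=u(0)$, we obtain $(h,hM_t)\eqd(h,hN_t)$.

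Consequently, for finitely supported $g$, we have $\langle h,M_tg\rangle\eqd\langle h,N_tg\rangle$ for almost every fixed $h$. By \eqref{eq:decay} the functions $M_tg$ and $N_tg$ decay parabolically. The approximation above, now with $\lambda=\xi$, gives $\langle fM_t,g\rangle\eqd\langle fN_t,g\rangle$ for all finitely supported $f$ and $g$. Varying $g$ gives $fM_t\eqd fN_t$. For general $f$, take a countable dense subset of its graph and use the continuity of the kernels and monotone convergence. \qed

\subsection{The half space directed landscape is a dual pair}

\begin{proposition}\label{prop:Ldual}
For every $\xi\in\R$, the families $(\cL_t^{-\xi})_{t>0}$ and $(\cL_t^{\xi})_{t>0}$ form a dual pair with drift $\xi$.
\end{proposition}

\begin{proof}
Property (S1) was noted in Theorem \ref{thm:DZ} and after it, and (S3) is Proposition \ref{prop:rev}. By scaling it suffices to prove (S2) for $t=1$, uniformly for $\rho$ in a bounded interval. On such an interval the tail bound in Theorem \ref{thm:DZ}(c) is uniform, because $\cL^\rho$ is stochastically increasing in $\rho$.

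Couple half space and full space exponential last passage percolation by giving them the same weights on $\{i>j\}$. The full space model and its geodesics converge to $\cL$ and its geodesics \cite{DV}. By \cite[Proposition 12.3]{DOV}, the full space geodesic from $(r,0)$ to $(r,1)$, in rescaled coordinates, touches the diagonal with asymptotic probability at most $Ce^{-cr^2}$.

Write $X(x,y)$ for the rescaled half space passage time. If the half space geodesic from $(r,0)$ to $(r,1)$ touches the diagonal, it meets the geodesic from $(0,0)$ to $(0,1)$. Switching the two paths gives $X(r,r)+X(0,0)\le X(r,0)+X(0,r)$. By Theorem \ref{thm:DZ}(a) and (c), this also has asymptotic probability at most $Ce^{-cr^2}$.

Suppose neither geodesic touches the diagonal. By the ordering of geodesics, neither does any geodesic with both endpoints in $[r,\infty)$. The two passage times then agree for all such endpoints. A joint subsequential limit gives the required coupling.
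\end{proof}

\section{Estimates and tightness for the KPZ equation}\label{sec:tight}

\subsection{Estimates at the wall and in the bulk}
In this subsection $H(x,y)=\cH_T^\omega(x,0;y,1)$ and $\bar H(x,y)=\bar\cH_T(x,0;y,1)$. Fix $\xi_0\ge0$ and $\omega_0>-\frac12$. Constants are uniform over $T\ge2$ and $\omega_T(-\xi_0)\le\omega\le\omega_0$.

\begin{lemma}\label{lem:wall}
For $r\ge1$, with probability at least $1-Ce^{-cr^2}$,
\[
H(0,r)\le-r^2/2,\qquad H(r,0)\le-r^2/2,\qquad|H(0,0)|\le r^2/4 .
\]
\end{lemma}

\begin{proof}
We may assume that $r$ is large. Let $G(r)=\bigoplus_{y\ge r}H(0,y)$. Apply Theorem \ref{thm:half}(b), in which $-\xi_0\le\xi\le(\omega_0+\frac12)\beta$, together with Theorem \ref{thm:full}(b). For $r'\ge0$ and $m\ge1$ this gives
\begin{equation}\label{eq:G}
\PP\big(G(r')>m-\tfrac78r'^2\big)\le Ce^{-cm^{3/2}},\qquad\PP(G(0)<-m)\le Ce^{-cm^{3/2}}.
\end{equation}
For the second bound, restrict the integral to $z\le1/\beta$.

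Let $h$ be the time $1$ solution with parameter $\omega_0$, started from the profile of Theorem \ref{thm:half}(c). Integrating \eqref{eq:TP}, with $x=0$ and $\omega'=\omega_0$, against the initial data gives
\[
H(0,y')-H(0,y)\le h(y')-h(y),\qquad y\le y'.
\]
Let $O$ be the oscillation of $h$ on $[0,r]$. By the explicit form of the profile, $\PP(O>r^2/20)\le Ce^{-cr^2}$. Integrating the last inequality over $y\in[r-1,r]$ with $y'=r$, and over $y'\in[0,r]$ with $y=0$, we get
\[
H(0,r)\le G(r-1)+O,\qquad re^{\beta(H(0,0)+O)}\ge e^{\beta G(0)}-e^{\beta G(r)}.
\]
With \eqref{eq:G}, this proves the upper bound on $H(0,r)$ and the lower bound on $H(0,0)$. The bound on $H(r,0)$ follows by time reflection.

For the upper bound on $H(0,0)$ we use unscaled variables. The function $Z^\omega(0,0;\cdot,T)$ is a superposition of the functions $Z^\omega(x,T-2;\cdot,T)$. So \eqref{eq:TP} gives
\[
Z^\omega(0,0;0,T)\int_0^\infty Z^\omega(0,T-2;y,T)\,dy\le Z^\omega(0,T-2;0,T)\int_0^\infty Z^\omega(0,0;y,T)\,dy .
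\]
The first factor on the right has bounded expectation. The integral on the right is controlled by \eqref{eq:G}, and the integral on the left by \eqref{eq:G} with $T=2$. Taking logarithms completes the proof.
\end{proof}

\begin{proposition}\label{prop:bulk}
For $r>0$, with probability at least $1-Ce^{-cr^2}$,
\[
|H(x,y)-\bar H(x,y)|\le\beta^{-1}\log2\qquad\text{for all }x,y\ge r .
\]
\end{proposition}

\begin{proof}
We may assume $r\ge2$. We evaluate the Green's functions at rescaled points. By Theorem \ref{thm:full}, outside probability $Ce^{-cr^2}$ we have $\bar Z(r,r)\le2Z^\infty(r,r)$ and $\bar H(r,r)\ge-r^2/4$. On the event of Lemma \ref{lem:wall},
\[
H(r,0)+H(0,r)-H(0,0)\le-\tfrac34r^2\le\bar H(r,r)-\beta^{-1}\log2 .
\]
So \eqref{eq:hit} gives $Z^\omega(r,r)-Z^\infty(r,r)\le\frac12\bar Z(r,r)\le Z^\infty(r,r)$. The ratios $Z^\omega/Z^\infty$ and $\bar Z/Z^\infty$ thus lie in $[1,2]$ at $(r,r)$. They are at least $1$ and nonincreasing in each variable, so they lie in $[1,2]$ on all of $[r,\infty)^2$.
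\end{proof}

\subsection{Tightness in space}
In the rest of this section $\omega=\omega_T(\xi)$ with $\xi$ fixed, and $\cH=\cH_T^\omega$.

\begin{lemma}\label{lem:sheet}
For fixed $s<t$, the function $\cH(\cdot,s;\cdot,t)$ is tight in $C(\R_+^2)$.
\end{lemma}

\begin{proof}
By \eqref{eq:rescale} it suffices to consider $H$. By Theorem \ref{thm:half}(a) and time reflection, $H(0,\cdot)$ and $H(\cdot,0)$ are tight. By symmetry it is enough to control $H(x,y')-H(x,y)$ for $x\le K$ and $y\le y'$. By \eqref{eq:quad} this increment is at least $H(0,y')-H(0,y)$.

For an upper bound, let $\psi$ vanish on $[0,K]$, equal $1$ on $[K+1,\infty)$, and be linear in between. Let $h$ be the time $1$ solution started from $b+L\psi$, where $b\sim\pi_\xi$. Write $e^{\beta h}=U+V$, where $U$ and $V$ are the contributions of the initial data on $[0,K]$ and on $(K,\infty)$.

Since $H(\cdot,0)$ is tight, the probability that $U(0)\le V(0)$ is close to one for $L$ large. By \eqref{eq:quad} the ratio $U/V$ is nonincreasing, so on this event $V\le e^{\beta h}\le2V$. Using \eqref{eq:quad} again,
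\[
H(x,y')-H(x,y)\le\beta^{-1}\log\frac{V(y')}{V(y)}\le h(y')-h(y)+\beta^{-1}\log2 .
\]
The law of $b+L\psi$ has a square integrable density with respect to $\pi_\xi$, which does not depend on $T$. Since $\pi_\xi$ is invariant, $h-h(0)$ is tight.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $\eta>0$. Each statement below holds with probability at least $1-\eta$ for large $T$, with constants independent of $T$.
\begin{enumerate}
\item[(a)] For fixed $s<t$ and $K$, we have $\cH(x,s;y,t)\le C-cy^2$ for all $x\le K$ and $y\ge0$. Also $\cH(x,s;y,t)\le C(1+x+y)$ for all $x,y\ge0$.
\item[(b)] Let $P\subset\R_+\times(-\infty,t)$ be compact, and let $r$ be large and fixed. Then
\[
\cH(p;z,t)\le\cH(p;z_0,t)+C-cz^2\qquad\text{for all }p\in P,\ z_0\in[r,r+1],\ z\ge r+1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) It suffices to treat $H$. Take $r\ge K$ large. On the event of Proposition \ref{prop:bulk}, for $x\le r\le y$,
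\[
H(x,y)\le H(x,r)+\bar H(r,y)-\bar H(r,r)+2\log2 .
\]
Theorem \ref{thm:full}(b) and Lemma \ref{lem:sheet} give the first bound. By this bound and its time reflection, it remains to bound $\bar H$ on $[r,\infty)^2$. For $x\in[n,n+1]$, \eqref{eq:quad} gives
\[
\bar H(x,y)\le\bar H(x,n)+\max\big\{\bar H(n+1,y)-\bar H(n+1,n),\ \bar H(n,y)-\bar H(n,n)\big\},
\]
where the two terms correspond to $y\ge n$ and $y\le n$. By Theorem \ref{thm:full}(b) and a union bound over $n$, we get $\bar H(x,y)\le C+x$.

(b) Choose $K$ and $s_0$ with $P\subset[0,K]\times(s_0,t)$. Write $\mathsf Z=e^{\beta\cH}$ and $o=(r,s_0)$. For $s\in(s_0,t)$ let
\[
\sigma_s(z_0)=\frac1{\mathsf Z(o;z_0,t)}\int_K^\infty\mathsf Z(o;x',s)\,\mathsf Z(x',s;z_0,t)\,dx'.
\]
By \eqref{eq:quad}, $\sigma_s$ is nondecreasing. Since $Z^\omega\ge Z^\infty$, we have $\sigma_s(r)\ge\bar Q(\gamma>K)\,\bar Z/Z^\omega$, where the polymer and the Green's functions go from $o$ to $(r,t)$. This holds for all rational $s$, hence for all $s$ by continuity. For $r$ large, Theorem \ref{thm:full}(c) and Proposition \ref{prop:bulk} show that this lower bound is at least $\frac14$ with probability close to one.

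For $p=(x,s)\in P$, $x'\ge K$ and $r\le z_0\le z$, \eqref{eq:quad} gives
\[
\mathsf Z(p;z,t)\,\mathsf Z(x',s;z_0,t)\le\mathsf Z(p;z_0,t)\,\mathsf Z(x',s;z,t).
\]
Multiply by $\mathsf Z(o;x',s)$ and integrate over $x'\ge K$. We obtain
\[
\cH(p;z,t)-\cH(p;z_0,t)\le\cH(o;z,t)-\cH(o;z_0,t)+\log4 .
\]
Part (a) and Lemma \ref{lem:sheet} conclude the proof.
\end{proof}

\subsection{Tightness in space and time}
The solution started from $\pi_\xi$ has Gaussian increments in space, and its increments in time are bounded in Lemma \ref{lem:time}. By dyadic chaining it is tight in $C(\R_+\times[0,\infty))$. By the Cameron--Martin theorem, so is the solution started from $b+\psi$, where $b\sim\pi_\xi$ and $\psi$ is any fixed Lipschitz function which is eventually constant. We deduce the tightness of the whole field by approximating it with finitely many such solutions.

\begin{proposition}\label{prop:tight}
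The field $\cH$ is tight in $C(\HH)$.
\end{proposition}

\begin{proof}
It suffices to consider $\cH(p;q)$ for $p\in P$ and $q\in P'$, where $P$ is a compact set lying strictly before a time $s_*$, and $P'$ is a compact set lying strictly after a time $t_*>s_*$. Put
\[
f_p(z)=\cH(p;z,s_*),\qquad F(z,z')=\cH(z,s_*;z',t_*),\qquad f'_q(z')=\cH(z',t_*;q).
\]
For a function $G$ on $\R_+^2$ let $J(G)=\bigoplus_{z,z'\ge0}(f_p(z)+G(z,z')+f'_q(z'))$, so that $\cH(p;q)=J(F)$. Fix $\eta\in(0,1)$. We work outside events of total probability $O(\eta)$.

\emph{Truncation.} Apply Lemma \ref{lem:growth}(b) to $f_p$, and its time reflection to $f'_q$. Suppose that
\begin{equation}\label{eq:class}
G(z,z')\le C'(1+z+z')\ \text{ on }\R_+^2,\qquad G\ge-C'\ \text{ on }[0,r+1]^2 .
\end{equation}
Let $m=\int_0^{r+1}e^{\beta f_p}\cdot\int_0^{r+1}e^{\beta f'_q}$. The square $[0,r+1]^2$ contributes at least $me^{-\beta C'}$ to $e^{\beta J(G)}$. For $R$ large, the complement of $[0,R]^2$ contributes at most $me^{\beta(C''-cR^2/2)}$. So there is an $R$, depending on $C'$ but not on $G,p,q,T$, such that restricting the integral to $[0,R]^2$ changes $J(G)$ by at most $\beta^{-1}\log2$.

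\emph{Approximation.} Let $b,b'\sim\pi_\xi$ be independent. By Lemmas \ref{lem:sheet} and \ref{lem:growth}(a) there is $C_1$ such that $F$ satisfies \eqref{eq:class} with constant $C_1$, and $|b(z)|,|b'(z)|\le C_1(1+z)$. Take the $R$ corresponding to $C'=5C_1+1$.

The function $E(z,z')=F(z,z')-b(z)-b'(z')$ is tight in $C([0,R]^2)$. Choose $L$ large and then a fine finite mesh $\{z_a\}\subset[0,R]$, and set $\psi_a(z)=-L|z\wedge R-z_a|$. Then
\[
F^\#(z,z')=b(z)+b'(z')+\max_{a,a'}\big(E(z_a,z_{a'})+\psi_a(z)+\psi_{a'}(z')\big)
\]
is within $\eta$ of $F$ on $[0,R]^2$ and satisfies \eqref{eq:class}. Therefore, uniformly in $p$ and $q$,
\[
\Big|\cH(p;q)-\max_{a,a'}\big(E(z_a,z_{a'})+\Phi_a(p)+\Phi'_{a'}(q)\big)\Big|\le\eta+C/\beta,
\]
where $\Phi_a(p)=\bigoplus_z(f_p+b+\psi_a)(z)$ and $\Phi'_{a'}(q)=\bigoplus_z(f'_q+b'+\psi_{a'})(z)$.

Up to time shift and reflection, $\Phi_a$ and $\Phi'_{a'}$ are solutions of the kind discussed before the proposition. Hence the maximum is tight in $C(P\times P')$. Since $\eta$ is arbitrary, so is $\cH$.
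\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We will use Laplace's method in the following form. If continuous functions $F_T$ converge locally uniformly to $F$, and $F_T(z)\le C-z$, then $\bigoplus_zF_T(z)\to\sup F$. The convergence is uniform over compact families.

\subsection{The critical window: proof of Theorem \ref{thm:main}(i)}
By Proposition \ref{prop:tight}, every sequence $T\to\infty$ has a subsequence along which $\cH_T^{\omega_T(\xi)}$ and $\cH_T^{\omega_T(-\xi)}$ converge in law to continuous fields $\cM$ and $\tilde\cM$. These inherit \eqref{eq:quad}, independence over disjoint time intervals, and invariance under time shifts and time reflection. Put $M_t=\cM(\cdot,0;\cdot,t)$ and $\tilde M_t=\tilde\cM(\cdot,0;\cdot,t)$.

By Lemma \ref{lem:growth}(a) and Laplace's method, the Chapman--Kolmogorov identity becomes the metric composition law, at any three fixed times. This gives (S1) and, by continuity, the triangle inequality. The same argument passes Proposition \ref{prop:rev} to the limit, which gives (S3).

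For (S2), apply Proposition \ref{prop:bulk} with $Tt$ and $rt^{-2/3}$ in place of $T$ and $r$, using \eqref{eq:rescale}. The constants are uniform in $t\le t_0$, because $|t^{1/3}\xi|$ is bounded. By Theorem \ref{thm:full}(a), a joint subsequential limit of the half space and full space kernels is the required coupling.

Thus $(M,\tilde M)$ is a dual pair with drift $\xi$. By Proposition \ref{prop:Ldual} and Theorem \ref{thm:unique}, $fM_t\eqd f\cL_t^{-\xi}$ for all $f$ and $t$. Theorem \ref{thm:DZ}(d) now gives $\cM\eqd\cL^{-\xi}$. \qed

\subsection{The unbound phase: proof of Theorem \ref{thm:main}(ii)}
Fix $\omega_0$ with $\omega\le\omega_0$ for all $T$. For $\xi\ge0$ and $T$ large we have $\omega_T(\xi)\le\omega$. By \eqref{eq:D},
\begin{equation}\label{eq:sandwich}
0\le\big(\cH_T^{\omega_T(\xi)}-\cH_T^\omega\big)(x,s;y,t)\le D_T^\xi(s,t):=D_T^{\omega_T(\xi),\omega_0}(s,t).
\end{equation}
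For fixed $s<t$, the quantity $D_T^\xi(s,t)$ is a nonnegative difference of two random variables. By Theorem \ref{thm:IMS} and \eqref{eq:rescale}, their laws have the same limit as $T\to\infty$ and then $\xi\to\infty$. Taking expectations of a bounded, continuous and strictly increasing function shows that $D_T^\xi(s,t)\to0$ in probability in this double limit.

We make this uniform for $s,t\in[-K,K]$ with $t-s\ge1/K$. Fix $k_0$ large. Let $s^+\ge s$ and $t^-\le t$ be the nearest points of $2^{-k_0}\mathbb Z$. By subadditivity, continuity and the inequality $D_T^\xi\le D_T^0$,
\[
D_T^\xi(s,t)\le D_T^\xi(s^+,t^-)+2\sum_{k>k_0}\ \max_{|j|\le(K+1)2^k}D_T^0\big(j2^{-k},(j+1)2^{-k}\big).
\]
By Lemma \ref{lem:time}, the sum is at most $C2^{-k_0/8}$ outside probability $C2^{-k_0}$, uniformly in $T$. There are finitely many pairs $(s^+,t^-)$. Hence the difference in \eqref{eq:sandwich} tends to zero in probability in the double limit, uniformly on compact sets. By case (i), $\cH_T^\omega$ is tight, and each of its limit points is the limit in law of $\cL^{-\xi}$ as $\xi\to\infty$.

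It remains to identify this limit with $\cL^{-\infty}$. Couple the last passage models of Theorem \ref{thm:DZ}(a) monotonically in $\alpha$. Path switching gives the zero temperature form of \eqref{eq:D}. So there is a coupling in which
\[
0\le(\cL^{-\xi}-\cL^{-\infty})(x,s;y,t)\le(\cL^{-\xi}-\cL^{-\infty})(0,s;0,t).
\]
By case (i) and Theorem \ref{thm:IMS}, $\cL_1^{-\xi}(0,0)$ has law $F_{\rm cross}(\,\cdot\,;\xi)$. By \cite[Theorem 1.4]{BBCS}, $\cL_1^{-\infty}(0,0)$ has law $F_{\rm GSE}$. As before, the right hand side tends to zero in probability as $\xi\to\infty$. This identifies the finite dimensional distributions of the limit. \qed

\subsection{Proofs of Corollaries \ref{cor:FP} and \ref{cor:LE}}
In case (i), combine the time reflection of Lemma \ref{lem:growth}(b) with Proposition \ref{prop:tight}. With probability close to one, $\cH_T^\omega(z,0;q)\le C-cz^2$ for all $z\ge0$ and all $q$ in a given compact subset of $\R_+\times(0,\infty)$. In case (ii) the same bound follows from $\cH_T^\omega\le\cH_T^{-1/2}$. Corollary \ref{cor:FP} now follows from Theorem \ref{thm:main} and Laplace's method.

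By \cite[Theorems 1.4 and 1.5]{DS}, the ensembles $\mathfrak H^{t,\alpha}$ are tight, and every limit point has the non-intersecting Brownian Gibbs property on $(-\infty,0)$. Theorem \ref{thm:main} identifies the top curve of every limit point. An ensemble with this Gibbs property is determined by the law of its top curve \cite{DM}, and continuity extends the identification to the endpoint $0$. This proves Corollary \ref{cor:LE}. \qed

\appendix

\section{Estimates on increments in time}\label{app}

\begin{lemma}\label{lem:time}
Fix $\xi\in\R$ and $\omega_0>-\frac12$. Let $h_t$ be the rescaled solution with $\omega=\omega_T(\xi)$ started from $\pi_\xi$. Let $\Delta(s,t)$ denote either $|h_t(y)-h_s(y)|$ or $D_T^{-1/2,\omega_0}(s,t)$. For every $q\ge1$,
\[
\PP\big(\Delta(s,s+\eps)>C\eps^{1/8}\big)\le C_q\eps^q,
\]
uniformly in $T\ge2$, $\eps\le1$, $s$ and $y$.
\end{lemma}

\begin{proof}
In both cases $\Delta$ is subadditive and its law is invariant under time shifts. Let $\tau=T\eps$.

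\emph{The case $\tau\ge2$.} By \eqref{eq:rescale} it suffices to prove that $\PP(\Delta(0,1)>Cr)\le Ce^{-cr}$ for $r\ge1$, uniformly in $T\ge2$, in $y$ and in bounded $\xi$. One then takes $r=\eps^{-1/6}$. For $D_T^{-1/2,\omega_0}$ this bound follows from Lemma \ref{lem:wall}.

For the stationary solution let $r$ be large, $y_1=y+r$ and $y_2=y+2r$. We discard events of probability $Ce^{-cr}$. The oscillations of the Brownian motions $h_0$ and $h_1$ on $[y,y_2]$ are at most $Cr$. By Proposition \ref{prop:bulk} and Theorem \ref{thm:full}(b), $H(y_1,y_2)-H(y_1,y_1)\le-r^2/2$. By \eqref{eq:quad},
\[
\bigoplus_{x\le y_1}\big(h_0(x)+H(x,y_2)\big)\le h_1(y_1)-\frac{r^2}2\le h_1(y_2)-\log2 .
\]
So the region $x\le y_1$ carries at most half of the integral defining $h_1(y_2)$. By Proposition \ref{prop:bulk}, $h_1(y_2)$ is within $2\log2$ of $\bigoplus_{x\ge y_1}(h_0(x)+\bar H(x,y_2))$. By Theorem \ref{thm:full}(b), the latter is within $Cr$ of $h_0(y_2)$. Hence $|h_1(y)-h_0(y)|\le Cr$.

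\emph{The case $\tau\le2$.} We use the standard short time moment bounds for \eqref{eq:SHE}. They follow by applying the Burkholder--Davis--Gundy inequality to the mild form, with the Gaussian bounds on the Robin heat kernel; see \cite[Sections 3 and 4]{Par}. For bounded $\omega$, $u\le2$, $k\ge2$ and Brownian initial data,
\[
\Big\|\frac{\mathscr Z(Y,u)}{\mathscr Z(Y,0)}-1\Big\|_k+\Big\|\sqrt{\pi u/2}\,Z^\omega(0,0;0,u)-1\Big\|_k\le C_ku^{1/4},
\]
uniformly in $Y\ge0$. By Markov's inequality, $\PP(\beta\Delta(0,u/T)>Cu^{1/8})\le C_ku^k$ for every $k$.

Divide $[0,\eps]$ into $n=\lceil T^{1/6}\rceil$ equal pieces and use subadditivity. Outside probability $C_kn(\tau/n)^k\le C'_k\eps^{(k-1)/6}$, we get
\[
\Delta(0,\eps)\le C\beta^{-1}n(\tau/n)^{1/8}\le CT^{-3/16}\tau^{1/8}\le C\eps^{1/8}.
\]
Since $k$ is arbitrary, the proof is complete.
\end{proof}

\end{document}
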